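\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\BL}{\operatorname{\mathbf{BL}}}
\newcommand{\bsH}{\boldsymbol{H}}
\newcommand{\bsp}{\boldsymbol{p}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}
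\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\avg}[1]{\left\langle#1\right\rangle}

\begin{document}

\title[The rank condition on nilpotent groups]{Brascamp--Lieb inequalities on nilpotent groups:\\ the rank condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth exponent of the discrete and the Kakeya forms of the Brascamp--Lieb inequality on homogeneous nilpotent groups. The subgroups involved are arbitrary homogeneous subgroups, of any dimensions and not necessarily normal, and the Lebesgue indices are arbitrary. The exponent is the largest defect in a rank condition in which rank is measured by volume growth. We deduce bounds for arbitrary subgroups of finitely generated torsion-free nilpotent groups. The proof constructs a Harder--Narasimhan filtration for entropy whose steps are subgroups.
\end{abstract}

\maketitle

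\section{Introduction and main results}\label{sec:intro}

A guiding principle in the theory of the Brascamp--Lieb inequalities \cite{BL76} is that their validity is decided by subgroups. For instance, let $\Gamma_1,\dots,\Gamma_J$ be subgroups of a finitely generated abelian group $\Gamma$. Then the inequality
\begin{equation}\label{eq:discrete}
\sum_{x\in\Gamma}\prod_j |f_j(x\Gamma_j)|\le C\prod_j\norm{f_j}_{\ell^{p_j}(\Gamma/\Gamma_j)}
\end{equation}
holds exactly when $\operatorname{rank}(K)\le\sum_j\operatorname{rank}(K/K\cap\Gamma_j)/p_j$ for all subgroups $K$ of $\Gamma$; see \cite{BCCT10,CDKSY}. Bennett and Cowling \cite{BC} carried the theory over to all locally compact abelian groups, interpreting the rank as an exponent of volume growth. They name the presence of subgroups that are not normal as one of the difficulties of the nonabelian case.

The aim of this paper is to show that, up to an arbitrarily small power of the scale, the same growth condition governs these inequalities on homogeneous nilpotent groups, with no assumption of normality.

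A \emph{homogeneous group} is a simply connected nilpotent Lie group $G$, which we identify with its Lie algebra, together with automorphisms $D_r$, $r>0$, given in some basis by $D_re_i=r^{a_i}e_i$, where $a_i\ge1$. Every Carnot group is an example. Let $\calS(G)$ be the set of \emph{homogeneous subgroups}, that is, dilation-invariant subalgebras, with the Grassmannian topology. The \emph{homogeneous dimension} of $K\in\calS(G)$ is defined by $\det(D_r|_K)=r^{Q(K)}$. We equip $G$ with a left-invariant metric $d$ such that $d(D_rx,D_ry)=r\,d(x,y)$, and write $B(r)$ for the closed ball of radius $r$ about the identity $e$. Then $Q(K)$ is the exponent of volume growth of $K\cap B(r)$. If $H\in\calS(G)$, the corresponding exponent for the image of $K$ in $G/H$ is $Q(K)-Q(K\cap H)$.

\begin{defn}
A \emph{datum} is a triple $(G,\bsH,\bsp)$, where $G$ is a homogeneous group, $\bsH=(H_1,\dots,H_J)\in\calS(G)^J$ and $\bsp=(p_1,\dots,p_J)\in[1,\infty)^J$. Its \emph{rank defect} is
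\begin{equation}\label{eq:kappa}
\kappa(G,\bsH,\bsp):=\max_{K\in\calS(G)}\Bigl(Q(K)-\sum_j\frac{Q(K)-Q(K\cap H_j)}{p_j}\Bigr).
\end{equation}
The \emph{rank condition} is the requirement that $\kappa(G,\bsH,\bsp)=0$.
\end{defn}

The expression in parentheses takes finitely many values, and vanishes when $K=\{e\}$. We study two forms of the Brascamp--Lieb inequality.

\begin{defn}
For $R\ge1$, the \emph{discrete Brascamp--Lieb constant} $\BL_R(G,\bsH,\bsp)$ is the least $C$ such that
\[
\sum_{x\in E}\prod_j|f_j(xH_j)|\le C\prod_j\norm{f_j}_{\ell^{p_j}(G/H_j)}
\]
for all $1$-separated subsets $E$ of $B(R)$ and all finitely supported $f_j$; the norms are taken with respect to counting measure.

A \emph{$\delta$-tube with direction $H\in\calS(G)$} is the closed $\delta$-neighbourhood of a left coset of $H$. The \emph{Kakeya form} of the inequality is \eqref{eq:kakeya} below.
\end{defn}

When $G$ is a vector space with its usual dilations, both forms are well understood. The rank condition is that of Bennett, Carbery, Christ and Tao \cite{BCCT08,BCCT10}. The Kakeya form began with the multilinear Kakeya inequality of Bennett, Carbery and Tao \cite{BCT}, and was extended to Brascamp--Lieb data in \cite{BBFL,Zh}. Maldague \cite{Ma} identified the growth exponent for general data as \eqref{eq:kappa}, and Zorin-Kranich \cite{ZK} proved the endpoint version.

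For nonabelian groups, most of the literature concerns integrals with respect to invariant measures on $G$ and the $G/H_j$. Cowling, Li and Liang \cite{CLL} showed that, for \emph{normal} homogeneous subgroups, this problem is equivalent to its linearisation. For other subgroups it belongs to the theory of Radon-like transforms \cite{TW}; see \cite{HuS} for the Heisenberg groups. Such integral inequalities do not directly yield the inequalities considered here, because nearby cosets of a subgroup that is not normal diverge, and so a tube is not a union of cosets. Our problem is closer to incidence geometry. Indeed, the first Heisenberg group is the space of incident point-line pairs in the plane; see \cite{FOP}. In that group, linear and bilinear Kakeya inequalities for horizontal lines were proved by F\"assler, Pinamonti and Wald \cite{FPW} and by Galanos \cite{Ga}. Johnsrude \cite{Jo} proved discrete inequalities for polynomial maps whose derivatives satisfy the linear rank and scaling conditions. We know of no earlier criterion for either of our inequalities that covers all homogeneous subgroups of a nonabelian group.

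Our main theorem provides one.

\begin{thm}\label{thm:main}
Let $G$ be a homogeneous group, $\bsp\in[1,\infty)^J$ and $\eps>0$.

\textup{(a)} Let $\Omega_1,\dots,\Omega_J$ be nonempty compact subsets of $\calS(G)$, and let $\kappa$ be the maximum of $\kappa(G,\bsH,\bsp)$ over $\bsH\in\prod_j\Omega_j$. Then
\begin{equation}\label{eq:kakeya}
\int_{B(1)}\prod_j\Bigl(\sum_{T\in\T_j}1_T(x)\Bigr)^{1/p_j}\,\mathrm{d}x
\le C_\eps\,\delta^{Q(G)-\kappa-\eps}\prod_j(\#\T_j)^{1/p_j}
\end{equation}
whenever $0<\delta\le1$ and $\T_j$ is a finite family of $\delta$-tubes with directions in $\Omega_j$, repetitions being allowed. The inequality fails if $\kappa+\eps$ is replaced by a number less than $\kappa$.

\textup{(b)} Let $\bsH\in\calS(G)^J$ and $\kappa=\kappa(G,\bsH,\bsp)$. Then
\[
\BL_R(G,\bsH,\bsp)\le C_\eps R^{\kappa+\eps}.
\]
If the Lie bracket and the subspaces $H_j$ are rational in some basis of eigenvectors of the dilations, then also $\BL_R(G,\bsH,\bsp)\gtrsim R^{\kappa}$.
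\end{thm}

The proof is stable enough to apply to groups without dilations. Let $\Gamma$ be a finitely generated torsion-free nilpotent group, and $B_R$ the ball of radius $R$ in a word metric. Each subgroup $\Lambda$ has a growth index $\gamma(\Lambda)$, such that $\#(\Lambda\cap B_R)\eqsim R^{\gamma(\Lambda)}$. It also determines a homogeneous subgroup $\gr\Lambda$ of the Carnot group $\gr\Gamma$ associated with $\Gamma$, and $Q(\gr\Lambda)=\gamma(\Lambda)$; see Section \ref{ssec:fg}.

\begin{cor}\label{cor:fg}
Let $\Gamma_1,\dots,\Gamma_J$ be arbitrary subgroups of $\Gamma$, and let $C(R)$ be the best constant in \eqref{eq:discrete} when the sum is restricted to $B_R$. Let $\kappa$ be the rank defect of $(\gr\Gamma,(\gr\Gamma_j),\bsp)$, and set
\[
\kappa_\Gamma:=\max_{\Lambda\le\Gamma}\Bigl(\gamma(\Lambda)-\sum_j\frac{\gamma(\Lambda)-\gamma(\Lambda\cap\Gamma_j)}{p_j}\Bigr).
\]
Then $R^{\kappa_\Gamma}\lesssim C(R)\lesssim_\eps R^{\kappa+\eps}$ for all $\eps>0$.
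\end{cor}

The exponents $\kappa_\Gamma$ and $\kappa$ agree if the maximum in \eqref{eq:kappa} is attained by the whole group. They also agree if $\Gamma$ is a lattice in a Carnot group, the $\Gamma_j$ are lattices in homogeneous subgroups, and some maximising $K$ meets $\Gamma$ in a lattice.

The next example shows that the theorem depends on the Lie bracket in an essential way.

\begin{example}[Three Lagrangian subspaces]\label{ex:maslov}
Let $G$ be the Heisenberg group $\R^n\times\R^n\times\R$, where $n\ge2$, with bracket $[(x,y,t),(x',y',t')]=(0,0,x\cdot y'-x'\cdot y)$. Take an invertible symmetric matrix $A$, let $p_1=p_2=p_3=p$, and set
\[
H_1=\{(x,0,0)\},\qquad H_2=\{(0,y,0)\},\qquad H_3=\{(x,Ax,0)\}.
\]
The homogeneous subgroups are the $V\times\R$, where $V$ is a subspace of $\R^{2n}$, and the $V\times\{0\}$, where $V$ is isotropic. Write $\sigma=\sum_j\dim(V\cap H_j)$. The rank condition says that $\sigma\le(3-p)Q(K)$ for all $K$.

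Since the $H_j$ are pairwise transverse, $\sigma\le\frac32\dim V$. Hence the largest value of $\sigma/Q(K)$ for subgroups of the first kind is $3n/(2n+2)$, which is at least $1$. If $A$ is definite and $V$ is isotropic, then the sum of the spaces $V\cap H_j$ is direct, since a relation between them gives a nonzero solution of $x\cdot Ax=0$. Thus $\sigma\le Q(K)$. If $A$ is indefinite, then such a solution exists, and $(x,0)$ and $(0,Ax)$ span a subgroup with $\sigma=3$ and $Q(K)=2$. The inequalities of Theorem \ref{thm:main} therefore hold with $\kappa=0$ precisely when
\[
p\le\frac{3(n+2)}{2(n+1)}\quad\text{if $A$ is definite,}\qquad\qquad p\le\frac32\quad\text{otherwise.}
\]
So the sharp range depends on the Maslov index of the triple. The linearised datum fails the linear rank condition when $p>3/2$, whatever $A$ is.
\end{example}

Our proof has two main ingredients. The first is a filtration. Given a random point $X$ of $G$ and $\theta\in[0,1]$, we look, in each range of scales, for a random coset of a subgroup $K_\theta$ that maximises the entropy of $X$ along the coset minus $\theta Q(K_\theta)$ per scale. The entropy of $X$ per scale is then essentially $\int_0^1Q(K_\theta)\,\mathrm{d}\theta$. We do the same inside the cosets of each $H_j$, and the theorem reduces to showing that the subgroups found there are contained in those found in $G$. In a vector space this is the usual argument for Harder--Narasimhan filtrations \cite{HN}, which compares $K$ and $K'$ with $K+K'$ and $K\cap K'$. In a nonabelian group, $KK'$ is not a subgroup. The second ingredient deals with this. It is a covering theorem, which shows that no set of bounded complexity can do better than a coset in the maximisation problem.

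Several ideas come from elsewhere. These include the entropic formulation of the inequalities \cite{CCE}, induction on scales \cite{Gu,BBFL}, and averaging entropy over scales \cite{HoS}. Resampling along a coset is an entropic form of Christ's method of refinements \cite{Ch}. Choosing sets of maximal density is familiar from work on the Kakeya problem \cite{WZ}. Our covering theorem is a uniform relative of the theorem of Magnani and Vittone \cite{MV} that submanifolds of Carnot groups blow up to subgroups at points of maximal degree.

The paper is arranged as follows. Section \ref{sec:background} fixes notation. Section \ref{sec:sim} reduces all the upper bounds to one entropy inequality, and Section \ref{sec:nec} proves the lower bounds. We prove the covering theorem in Section \ref{sec:cover} and the entropy inequality in Section \ref{sec:gen}. Section \ref{sec:rem} contains a further example and describes what remains open.

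\section{Notation and background}\label{sec:background}

We write $c_j=1/p_j$ and $c=\sum_jc_j$. Logarithms are to base $2$. The constants implicit in $\lesssim$, $\eqsim$ and $O(\cdot)$ may depend on the datum.

\subsection{Homogeneous groups}
All homogeneous metrics are bi-Lipschitz equivalent, so we may choose a convenient one. By a theorem of Hebisch and Sikora \cite{HeS}, after rescaling the basis $(e_i)$ we may take $d(x,y)=|x^{-1}y|$, where $B(1)$ is the unit ball of the euclidean norm $\norm{\cdot}$ for which $(e_i)$ is orthonormal. Every $B(r)$ is then an ellipsoid, and
\begin{equation}\label{eq:norms}
\norm{x}\le|x|\le\norm{x}^{1/\max_ia_i}\qquad\forall x\in B(1).
\end{equation}
Each $K\in\calS(G)$ is a homogeneous group of the same kind, and its Lebesgue measure is left and right invariant. The space $\calS(G)$ is compact, and $Q$ is locally constant on it.

Let $\cov(S,r)$ be the least number of balls of radius $r$ needed to cover $S$. Comparison of volumes shows that, uniformly in $K\in\calS(G)$,
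\begin{equation}\label{eq:cov}
\cov(K\cap B(R),r)\eqsim(R/r)^{Q(K)}\qquad\text{when }0<r\le R.
\end{equation}

\subsection{Finitely generated groups}\label{ssec:fg}
A finitely generated torsion-free nilpotent group $\Gamma$ is a lattice in its Mal'cev completion, which we identify with a Lie algebra $\mathfrak n$ with group law $*$. Let $(\mathfrak n^i)$ be the lower central series. Then $\gr\Gamma$ is the Carnot group $\bigoplus_i\mathfrak n^i/\mathfrak n^{i+1}$. If a subgroup $\Lambda$ spans the subalgebra $\mathfrak l$, then $\gr\Lambda=\bigoplus_i(\mathfrak l\cap\mathfrak n^i)/(\mathfrak l\cap\mathfrak n^{i+1})$.

A choice of complements identifies $\mathfrak n$ with $\gr\Gamma$ as a vector space. As $r\to\infty$,
\begin{equation}\label{eq:cone}
D_{1/r}(D_rx*D_ry)\to xy\quad\text{locally uniformly,}\qquad D_{1/r}\mathfrak l\to\gr\Lambda .
\end{equation}
The word length of $x\in\Gamma$ is comparable to $|x|$, and counting lattice points gives $\#(\Lambda\cap B_R)\eqsim R^{Q(\gr\Lambda)}$. For these facts, see \cite{Ba,Gui,Br}.

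\subsection{Entropy}
All random variables in Sections \ref{sec:sim} and \ref{sec:gen} take finitely many values. We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information.

For each $i\ge0$, fix a maximal $2^{-i}$-separated subset $\mathcal N_i$ of $G$. Given a random point $X$ and an integer $N$, let $X_N$ be the point of $\mathcal N_N$ nearest to $X$. For $i<N$, let $X_i$ be the point of $\mathcal N_i$ nearest to $X_{i+1}$. Ties are broken by a fixed rule. Then $X_{i+1}$ determines $X_i$, and $d(X,X_i)\le2^{1-i}$. If a random variable $V$ determines a set $S$ that contains $X$, then
\begin{equation}\label{eq:entcov}
\Ent(X_i\mid V)\le\E\log\cov(S,2^{-i})+O(1).
\end{equation}
In particular, $\Ent(X_{i+1}\mid X_i)=O(1)$. The chain rule therefore gives, for any $V$ and $1\le M\le n$,
\begin{equation}\label{eq:telescope}
\sum_{t=i}^{i+n-M}\Ent(X_{t+M}\mid X_t,V)=M\,\Ent(X_{i+n}\mid X_i,V)+O(M^2).
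\end{equation}

\subsection{Tame families}
A \emph{tame family} is a collection of fibres of a single set definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. It is \emph{bounded} if its members lie in a fixed ball. The group law, the dilations and the metric are definable. A fixed first-order construction, possibly with real parameters, turns tame families into tame families.

We use the following standard facts; see \cite{vdD,vdDM,YC} for the first two. The bounds in them depend only on the family.
\begin{enumerate}
\item[(T1)] Each member of a tame family is a disjoint union of boundedly many locally closed $C^1$ submanifolds, which belong to a tame family. The frontier $\partial S=\overline S\setminus S$ of a nonempty definable set $S$ has smaller dimension than $S$.
\item[(T2)] A member of a bounded tame family has boundedly many components. Two points of a component may be joined within it by a piecewise $C^1$ path of bounded length. A member of dimension $k$ has bounded $k$-dimensional volume.
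\item[(T3)] In a semialgebraic family of bounded sets of dimension at most $k$, the $k$-dimensional volume is a definable function of the parameters. Indeed, by a theorem of Comte, Lion and Rolin \cite{CLR}, it is a polynomial in globally subanalytic functions and their logarithms.
\end{enumerate}

\section{Simplifications}\label{sec:sim}

Fix a datum $(G,\bsH,\bsp)$ with rank defect $\kappa$. In this section we deduce the upper bounds from the following theorem, which is proved in Section \ref{sec:gen}.

\begin{thm}\label{thm:entropy}
For every $\eps>0$, the following holds for all sufficiently large $N$. If $X$ is a random point of $B(1)$, and each $Y_j$ is a random left coset of $H_j$ such that $d(X,Y_j)\le2^{-N}$, then
\begin{equation}\label{eq:entropy}
\Ent(X_N)-\sum_jc_j\Inf(X_N;Y_j)\le(\kappa+\eps)N.
\end{equation}
\end{thm}

\subsection{Induction on scales}
Let $(E,\varrho)$ be a finite metric space, and let $\T_1,\dots,\T_J$ be finite families of subsets of $E$. We call this configuration \emph{$(A,\eta)$-flat at scale $r$} if every closed ball $B$ of radius $r$ in $E$ admits a map $\psi:B\to B(1)$ such that
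\[
\frac{\varrho(y,z)}{Ar}-\eta\le d(\psi(y),\psi(z))\le\frac{A\varrho(y,z)}{r}+\eta\qquad\forall y,z\in B,
\]
and $\psi(T\cap B)$ lies in an $\eta$-tube with direction $H_j$ for each $T\in\T_j$. We call $E$ \emph{$A$-doubling} if every ball may be covered by $A$ balls of half the radius.

\begin{prop}\label{prop:flat}
Given $\eps>0$ and $A\ge1$, there exist $\eta\in(0,1/2]$ and $C$ with the following property. Suppose that $0<r_0\le R$, and that $E$ is $A$-doubling, $r_0$-separated and of diameter at most $R$. If the configuration is $(A,\eta)$-flat at all scales in $[r_0,R]$, then
\[
\sum_{x\in E}\prod_j\Bigl(\sum_{T\in\T_j}1_T(x)\Bigr)^{c_j}\le C(R/r_0)^{\kappa+\eps}\prod_j(\#\T_j)^{c_j}.
\]
\end{prop}

\begin{proof}
We may assume that the left hand side is not zero. Let $g_j(x)$ be the proportion of members of $\T_j$ that contain $x$. Choose $X\in E$ with probability proportional to $\prod_jg_j^{c_j}$, and then choose $T_j$ uniformly among the members of $\T_j$ that contain $X$. Then $\Inf(X;T_j)\le\log\#\T_j-\Ent(T_j\mid X)=-\E\log g_j(X)$, so
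\begin{equation}\label{eq:duality}
\log\sum_{x}\prod_jg_j(x)^{c_j}=\Ent(X)+\sum_jc_j\E\log g_j(X)\le\Ent(X)-\sum_jc_j\Inf(X;T_j).
\end{equation}

Let $\eta=2^{-N}$, where $N$ is large, and let $\rho_s=\eta^sR$. Let $s_1$ be the least positive integer such that $\rho_{s_1}\le r_0$. Put $X^{s_1}=X$. For $0<s<s_1$, let $X^s$ be the point nearest to $X^{s+1}$ in a maximal $\rho_s/2$-separated subset of $E$, and let $X^0$ be constant. Then $\varrho(X,X^s)\le\rho_s$. By the chain rule, the right hand side of \eqref{eq:duality} is the sum over $0\le s<s_1$ of
\begin{equation}\label{eq:onestep}
\Ent(X^{s+1}\mid X^s)-\sum_jc_j\Inf(X^{s+1};T_j\mid X^s).
\end{equation}

Condition on $X^s$, take the map $\psi$ for the ball of radius $\rho_s$ about $X^s$, and put $Z=\psi(X)$. Each of $X^{s+1}$ and $Z_N$ determines the other up to $O_A(1)$ possibilities, by the distortion bounds and the doubling of $E$ and $G$. Further, $T_j$ determines a coset $Y_j$ of $H_j$ such that $d(Z,Y_j)\le2^{-N}$, and $\Inf(Z_N;T_j)\ge\Inf(Z_N;Y_j)$. By Theorem \ref{thm:entropy}, if $N$ is large enough then \eqref{eq:onestep} is at most $(\kappa+\eps/2)N+O_A(1)\le(\kappa+\eps)N$. Since $s_1N\le\log(R/r_0)+N$, the result follows.
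\end{proof}

\subsection{The upper bounds}
All subsets of $G$ are doubling with a common constant, and so are all subsets of $\Gamma$.

For Theorem \ref{thm:main}(b), by approximation and homogeneity we may assume that the functions $|f_j|^{p_j}$ are integer-valued. Let $\T_j$ consist of the sets $E\cap xH_j$, with multiplicity $|f_j(xH_j)|^{p_j}$. On the ball of radius $r$ about $x$, define $\psi(y)=D_{1/r}(x^{-1}y)$. These maps show that the configuration is $(1,0)$-flat at every scale, so Proposition \ref{prop:flat} applies.

For Theorem \ref{thm:main}(a), first fix $\bsH\in\prod_j\Omega_j$, and take $\eta$ from Proposition \ref{prop:flat}. Suppose that each direction $H$ occurring in $\T_j$ is so close to $H_j$ that $H\cap B(4)$ lies within $\eta/2$ of $H_j$. The integral in \eqref{eq:kakeya} is bounded by a multiple of $\delta^{Q(G)}$ times the corresponding sum over a maximal $\delta$-separated subset of $B(1)$, with tubes of radius $2\delta$. Split this set into $O_\eta(1)$ sets that are $r_0$-separated, where $r_0=4\delta/\eta$. With the same maps $\psi$, each resulting configuration is $(1,\eta)$-flat at all scales $r\ge r_0$, and \eqref{eq:kakeya} follows. In general, by compactness, we may partition each $\Omega_j$ into finitely many sets so small that every product of them is covered by the case just treated. We then sum.

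For Corollary \ref{cor:fg}, take $G=\gr\Gamma$ and $H_j=\gr\Gamma_j$. Give $B_R$ the word metric, and form $\T_j$ from cosets of $\Gamma_j$ as before. On the ball of radius $r$ about $x$, put $\psi(y)=D_{1/(A_0r)}(x^{-1}*y)$, where $A_0$ is a large constant. By \eqref{eq:cone}, the difference between $\psi(y)^{-1}\psi(z)$ and $D_{1/(A_0r)}(y^{-1}*z)$ tends to $0$ uniformly as $r\to\infty$. When $y^{-1}*z\in\Gamma_j$, so does the distance of the latter point from $H_j$. Thus, for a fixed $A$ and every $\eta$, the configuration is $(A,\eta)$-flat at all scales above some $r_0(\eta)$. Split $B_R$ into $O_\eta(1)$ sets that are $r_0$-separated, and apply Proposition \ref{prop:flat}.

\section{Necessity of the rank condition}\label{sec:nec}

Let $K$ attain the maximum in \eqref{eq:kappa}, and write $K_j=K\cap H_j$. In part (a) of the theorem, we first choose $\bsH$ with the largest rank defect.

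\subsection{Tubes}
Let $\delta\le1/2$, and put $P=K\cap B(\delta/2)$ and $U_j=K_j\cap B(1/2)$. The function $x\mapsto\int_{U_j}1_P(xu^{-1})\,\mathrm{d}u$ on $K$ vanishes outside $PU_j$, is $O(\delta^{Q(K_j)})$, and has integral comparable to $\delta^{Q(K)}$. Hence $PU_j$ has measure $\gtrsim\delta^{Q(K)-Q(K_j)}$ in $K$.

Choose $x$ uniformly in $K\cap B(1)$. If $y\in K\cap B(1/4)$, then the $\delta$-tube about $xH_j$ contains $yB(\delta/2)$ whenever $x\in yPU_j$. So each point of $(K\cap B(1/4))B(\delta/2)$ lies in this tube with probability $\gtrsim\delta^{Q(K)-Q(K_j)}$. The set of these points has measure $\gtrsim\delta^{Q(G)-Q(K)}$. Let $\T_j$ consist of a large number of independent tubes of this kind. By the law of large numbers and Fatou's lemma, we may arrange that the integral in \eqref{eq:kakeya} is $\gtrsim\delta^{Q(G)-\kappa}\prod_j(\#\T_j)^{c_j}$.

\subsection{Discrete sets}
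If $E$ is a finite subset of a group and $H$ is a subgroup, then
\begin{equation}\label{eq:ruzsa}
\#\{xH:x\in E\}\cdot\#(E\cap H)\le\#(EE).
\end{equation}
Take $E=\Lambda\cap B_R$, and let $f_j$ be the indicator function of the image of $E$ in $\Gamma/\Gamma_j$. Then \eqref{eq:ruzsa} gives the lower bound in Corollary \ref{cor:fg}.

For Theorem \ref{thm:main}(b) we use a model set, in the sense of Meyer \cite{Me}. Consider the homogeneous subgroups that meet each eigenspace of the dilations in $G$ and in the $H_j$ in the same dimension as $K$ does. They form a semialgebraic set defined over the rationals, which must contain a real algebraic point. So we may assume that $K$ is defined over a real number field $F$, with ring of integers $\mathcal O$. Choose a basis of $K$ consisting of eigenvectors defined over $F$, and scale it so that the group law has coefficients in $\mathcal O$.

Let $E(R,A)$ be the set of $x\in K\cap B(R)$ whose coordinates lie in $\mathcal O$ and have modulus at most $A$ under every embedding of $F$ other than the given one. Fix $A$ large. For large $R$, counting lattice points in the Minkowski embedding shows that
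\[
\#E(R,A)\eqsim_AR^{Q(K)}\qquad\text{and}\qquad\#(E(R,A)\cap H_j)\gtrsim R^{Q(K_j)}.
\]
For the second estimate, use a basis of eigenvectors for $K_j$ with coordinates in $\mathcal O$. The set $E(R,A)$ is symmetric, and $E(R,A)E(R,A)\subseteq E(2R,A')$ for some $A'$ independent of $R$. A nonzero element of $\mathcal O$ has field norm at least $1$ in modulus, so $|x|\gtrsim1$ for all $x\in E(2R,A')\setminus\{e\}$. A fixed dilate of $E(R,A)$ is therefore $1$-separated, and \eqref{eq:ruzsa} gives $\BL_R(G,\bsH,\bsp)\gtrsim R^\kappa$.

\section{Covering tame sets by tubes}\label{sec:cover}

We now show that a tame set may be cut into a few pieces, each of which resembles a subgroup at most scales. Moreover, the sizes of these subgroups are controlled by the covering number of the set.

Let $\Sigma$ be a $k$-dimensional $C^1$ submanifold of $G$. For $x\in\Sigma$, left translate the tangent space at $x$ to $e$, and let $\omega(x)\in\bigwedge^kG$ be its unit $k$-vector. We fix the sign by requiring the first nonzero coordinate to be positive. We write $\vol$ for $k$-dimensional volume in the left-invariant Riemannian metric. The dilations are automorphisms, so they act on left translated tangent vectors by $D_r$. In particular,
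\begin{equation}\label{eq:jacobian}
\vol(D_r\Sigma)=\int_\Sigma\norm{D_r\omega(x)}\,\mathrm{d}\!\vol(x).
\end{equation}

\begin{lem}\label{lem:sheet}
Let $\calA$ be a tame family of locally closed $k$-dimensional $C^1$ submanifolds, where $k\ge1$. There exists $b$ such that, for every $\tau>0$, the following holds when $\eta$ is small enough. Suppose that $\Sigma\in\calA$, that $e\in\Sigma$, and that $\partial\Sigma\cap B(1)=\emptyset$. Suppose also that $\xi$ is a unit $k$-vector and $\omega(x)$ is within $\eta$ of $\pm\xi$ for all $x\in\Sigma$. Then:
\begin{enumerate}
\item $\vol(\Sigma\cap B(1/3))\gtrsim1$;
\item if $D_r\xi=r^q\xi$ for all $r$, then $\Sigma\cap B(2)$ is covered by $b$ tubes of radius $\tau$ whose direction has homogeneous dimension $q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the tangent space of $\Sigma$ at $e$. In a fixed small neighbourhood of $e$, the set $\Sigma$ is closed and its euclidean tangent spaces make small angles with $V$. Hence $\Sigma\cap B(1/3)$ contains the graph of a $1$-Lipschitz $C^1$ function over a disc about $0$ in $V$, whose radius depends only on $G$. This proves (1).

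For (2), consider a sequence of manifolds as in the statement, with $\eta\to0$. After passing to a subsequence, $q$ is constant, the planes $V$ converge to a plane $K$, and the graphs converge uniformly. The tangent space of a graph at $x$ approaches the left translate of $K$ by $x$, so the convergence is in $C^1$. The limit is an integral manifold of the left-invariant distribution defined by $K$. It is smooth, since its derivative is a smooth function of position. Brackets of vector fields tangent to it are again tangent to it, so $K$ is a subalgebra. Since $D_r$ multiplies the $k$-vector of $K$ by $r^q$, we have $K\in\calS(G)$ and $Q(K)=q$.

Thus, if $\eta$ is small, all the left translated tangent spaces of $\Sigma$ are as close as we wish to some $K\in\calS(G)$ with $Q(K)=q$. By (T2), two points $y$ and $z$ of one component of $\Sigma\cap B(2)$ are joined by a path in that component of bounded length. Project the left translated velocity of this path orthogonally onto $K$, and integrate, starting at $y$. The new path lies in $yK$. By Gr\"onwall's inequality, it ends within $\tau$ of $z$ when $\eta$ is small. So each component lies in one $\tau$-tube, and we take $b$ to be a bound for the number of components.
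\end{proof}

In the next theorem it is important that $b$ does not depend on $m$.

\begin{thm}\label{thm:cover}
Let $\calA$ be a bounded tame family of subsets of $G$. There exists $b$, and for all integers $m\ge1$ and all $\tau\in(0,1]$ there exists $C$, such that the following holds. For each integer $L\ge1$, every nonempty $S\in\calA$ is a union of at most $(2L)^C$ pieces, and to each piece we may attach numbers $q_0,\dots,q_{L-1}\ge0$ such that:
\begin{enumerate}
\item[(i)] for each $l$, the part of the piece in any ball of radius $2^{-lm}$ is covered by $b$ tubes of radius $\tau2^{-(l+1)m}$ whose directions have homogeneous dimension at most $q_l$;
\item[(ii)] $m\sum_lq_l\le\log\cov(S,2^{-Lm})+C$.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on the largest dimension $k$ of a member of $\calA$. If $k=0$, the pieces are points and all $q_l$ are $0$. Suppose that $k\ge1$. Below, $C$ may depend on $\calA$, $m$ and $\tau$. The auxiliary sets that we construct lie in tame families that depend only on $\calA$, since $m$, $\tau$ and $L$ enter their definitions only through real parameters. We may split $S$ into $(2L)^C$ such sets and treat them separately, because $\cov$ is monotone. Note also that (i) is trivial when $q_l=Q(G)$, and that making this choice for $C$ values of $l$ is harmless in (ii).

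\emph{Step 1: freezing the tangent space.} By (T1) and induction, we may assume that $S$ is a $k$-dimensional $C^1$ manifold. Let $\eta$ be small, depending on $\calA$, $m$ and $\tau$. Split $S$ into $(2L)^C$ parts, on each of which every coordinate of $\omega$ either has modulus at most $\eta2^{-LmQ(G)}$, or has constant sign and varies by a factor of at most $1+\eta$. Using (T1) and induction again, we may assume that $S$ is a locally closed $k$-dimensional $C^1$ manifold contained in one part.

Fix $x_0\in S$. For $r\ge1$, the map $D_r$ acts diagonally on $\bigwedge^kG$, with eigenvalues between $1$ and $r^{Q(G)}$. Hence
\begin{equation}\label{eq:frozen}
\norm{D_{2^{lm}}(\omega(x)-\omega(x_0))}\lesssim\eta\norm{D_{2^{lm}}\omega(x_0)}\qquad\text{when $x\in S$ and $0\le l\le L$}.
\end{equation}
Write $\omega(x_0)$ as a sum of nonzero vectors $\omega_q$ such that $D_r\omega_q=r^q\omega_q$, and put
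\[
w(l)=\max_q\,\bigl(lmq+\log\norm{\omega_q}\bigr).
\]
Let $q(l)$ attain the maximum. Then $mq(l)\le w(l+1)-w(l)$. By \eqref{eq:jacobian} and \eqref{eq:frozen},
\begin{equation}\label{eq:volumes}
\vol(D_{2^{lm}}S)\eqsim2^{w(l)}\vol(S).
\end{equation}
Call $l$ \emph{good} if the largest term in the definition of $w(l)$ exceeds all the others by at least $\log(1/\eta)$. The terms have distinct slopes, taken from a fixed finite set, so all but $C$ values of $l$ are good.

Now split $S$ according to the least $l_0\in\{0,\dots,L-1\}$ such that $d(x,\partial S)>2^{-l_0m}$, taking $l_0=L$ if there is none. Fix $l_0$, and let $S'$ be the corresponding part, which we assume is nonempty.

\emph{Step 2: the scales $l\ge l_0$.} Put $q_l=q(l)$ if $l$ is good, and $q_l=Q(G)$ otherwise. If $y\in S'$ and $l_0\le l<L$, then Lemma \ref{lem:sheet} applies to $D_{2^{lm}}(y^{-1}S)$, by \eqref{eq:frozen}, with $\tau2^{-m}$ in place of $\tau$. When $l$ is good, we may take $\xi=\omega_{q(l)}/\Vert\omega_{q(l)}\Vert$. A ball of radius $2^{-lm}$ that contains $y$ lies in $yB(2^{1-lm})$, so part (2) of the lemma gives (i).

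If $l_0<L$, then (T2), formula \eqref{eq:volumes} and part (1) of the lemma give, in turn,
\[
\cov(S,2^{-Lm})\gtrsim\vol(D_{2^{Lm}}S)\eqsim2^{w(L)-w(l_0)}\vol(D_{2^{l_0m}}S)\gtrsim2^{w(L)-w(l_0)}\cov(S',2^{-l_0m}),
\]
with constants depending on $\calA$. Therefore
\begin{equation}\label{eq:fine}
m\sum_{l\ge l_0}q_l\le\log\cov(S,2^{-Lm})-\log\cov(S',2^{-l_0m})+C.
\end{equation}
This also holds, trivially, when $l_0=L$. If $l_0=0$, we are done.

\emph{Step 3: the scales $l<l_0$.} Let $r=2^{-(l_0-1)m}$, and put $S^*=\{z\in\partial S:d(z,S')\le r\}$. Since $\partial S$ is compact, every $x\in S'$ lies within $r$ of a point $x^*\in S^*$. Further, $\dim S^*<k$, and
\begin{equation}\label{eq:coarse}
\cov(S^*,2^{-l_0m})\le C\cov(S',2^{-l_0m}).
\end{equation}
Apply the inductive hypothesis to $S^*$, with $l_0$ and $\tau/2$ in place of $L$ and $\tau$. Split $S'$ according to the piece of $S^*$ that contains $x^*$, and use the numbers $q_0,\dots,q_{l_0-1}$ of that piece.

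If $r\le\frac12\tau2^{-(l+1)m}$, then (i) holds for $l$, with $b$ multiplied by a doubling constant of $G$. This covers all but $C$ values of $l<l_0$, and for the others we reset $q_l=Q(G)$. Finally, (ii) follows from (ii) for $S^*$, together with \eqref{eq:fine} and \eqref{eq:coarse}.
\end{proof}

\section{The entropy inequality}\label{sec:gen}

We now prove Theorem \ref{thm:entropy}. The left hand side of \eqref{eq:entropy} is equal to
\[
\sum_jc_j\Ent(X_N\mid Y_j)-(c-1)\Ent(X_N),
\]
while $\kappa$ is the maximum of $\sum_jc_jQ(K\cap H_j)-(c-1)Q(K)$. If $c\le1$, then the theorem follows from \eqref{eq:cov} and \eqref{eq:entcov}, on taking $K=G$. So assume that $c>1$.

Suppose that the theorem fails for some $\eps>0$. For each $N$ in an infinite set, fix $(X,Y_1,\dots,Y_J)$ that violates \eqref{eq:entropy}, and fix a nonprincipal ultrafilter on this set. Given a bounded quantity $u(N,i)$, defined for $0\le i\le N-O(1)$, write $\avg{u}$ for the limit of $N^{-1}\sum_iu(N,i)$ along the ultrafilter. This average is unchanged by a fixed shift of $i$. It is convenient to put $H_0=Y_0=G$.

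\subsection{Optimal cosets}
For $0\le j\le J$, $\theta\in[0,1]$ and $i+n\le N$, define
\begin{equation}\label{eq:phi}
\phi_j(\theta;i,n)=\sup_W\bigl(\Ent(X_{i+n}\mid X_i,Y_j,W)-\theta n\,\E Q(K)\bigr).
\end{equation}
Here $W=yK$ runs over all random cosets, jointly distributed with $(X,Y_j)$, such that $K\in\calS(H_j)$ and $d(X,W)\le2^{-i-n}$. Both $y\in G$ and $K$ may be random. We call $W$ \emph{optimal} if it comes within $1$ of the supremum.

The choice $W=\{X\}$ shows that $\phi_j\ge0$, and clearly $\phi_j=O(n)$. Further,
\begin{equation}\label{eq:ends}
\phi_j(0;i,n)=\Ent(X_{i+n}\mid X_i,Y_j)\qquad\text{and}\qquad\phi_j(1;i,n)=O(1).
\end{equation}
For the first statement take $W=Y_j$, and for the second use \eqref{eq:cov} and \eqref{eq:entcov}.

A coset that is admissible for $(i,n+n')$ is admissible for both $(i,n)$ and $(i+n,n')$. Hence $\phi_j(\theta;i,n+n')\le\phi_j(\theta;i,n)+\phi_j(\theta;i+n,n')$. By Fekete's lemma,
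\[
\Phi_j(\theta,n):=\frac1n\avg{\phi_j(\theta;\cdot\,,n)}
\]
converges to a limit $\Phi_j(\theta)$ as $n\to\infty$.

The covering theorem shows that nothing is gained by allowing tame sets in place of cosets in \eqref{eq:phi}.

\begin{lem}\label{lem:tame}
Let $\calA$ be a bounded tame family of subsets of $H_j$. Let $M=Lm$, and suppose that $t+M\le N$. Suppose that a random variable $V$ determines $g\in G$ and $S\in\calA$, and that $D_{2^t}(g^{-1}X)$ always lies within $2^{1-M}$ of a point of $S$. Then
\[
\Ent(X_{t+M}\mid X_t,Y_j,V)\le\theta\,\E\log\cov(S,2^{-M})+\sum_{l=0}^{L-1}\phi_j(\theta;t+lm,m)+O_{\calA}(L)+O_{\calA,m}(\log2L).
\]
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:cover} in the group $H_j$, with $\tau=1/2$, to each value of $S$. Choose a point $x\in S$ as in the hypothesis, as a function of $(X,V)$, and let $\alpha$ be the index of a piece that contains $x$. Conditioning on $\alpha$ lowers the left hand side by at most $O_{\calA,m}(\log2L)$.

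Let $l\le L-3$. Given $V$, $\alpha$ and $X_{t+lm}$, the point $x$ lies in a known piece and in a known ball of radius $4\cdot2^{-lm}$. It therefore lies in one of $O_{\calA}(1)$ known tubes of radius $\frac12 2^{-(l+1)m}$. Take the central coset of such a tube, dilate it by $2^{-t}$, and translate it by $g$. This gives a random coset $W=yK$ such that $K\in\calS(H_j)$, $Q(K)\le q_l$ and
\[
d(X,W)\le2^{-t}\bigl(\tfrac122^{-(l+1)m}+2^{1-M}\bigr)\le2^{-t-(l+1)m}.
\]
Hence
\begin{align*}
\Ent(X_{t+(l+1)m}\mid X_{t+lm},Y_j,V,\alpha)
&\le\Ent(X_{t+(l+1)m}\mid X_{t+lm},Y_j,W)+O_{\calA}(1)\\
&\le\phi_j(\theta;t+lm,m)+\theta m\,\E q_l+O_{\calA}(1).
\end{align*}
For the last two values of $l$, the left hand side is $O(m)$. Sum over $l$, and use Theorem \ref{thm:cover}(ii).
\end{proof}

\subsection{The optimal subgroups are nested}
We write $K\subset_\eta K'$ if every unit vector in $K$ lies within euclidean distance $\eta$ of $K'$.

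\begin{prop}\label{prop:nested}
Let $1\le j\le J$, $0\le\theta'<\theta\le1$ and $0<\eta<1$. For all $N$, $i$ and $n$, let $W=yK$ be optimal for $\phi_j(\theta;i,n)$ and $W'=y'K'$ be optimal for $\phi_0(\theta';i,n)$, on a common probability space. Then
\[
\lim_{n\to\infty}\avg{\Prob(K\not\subset_\eta K')}=0.
\]
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:tame} to two sets $U_0$ and $S$, which play the roles of $K\cap K'$ and $KK'$.

Fix an integer $a>\max_ia_i$. Take integers $m$ and $L$, and put $M=Lm$ and $M'=aM$. By \eqref{eq:norms}, if $M$ is large enough then
\begin{equation}\label{eq:conj}
|k^{-1}hk|\le2^{-M-2}\qquad\text{whenever $|h|\le2^{1-M'}$ and $|k|\le6$.}
\end{equation}
By compactness, we may approximate $K'$ by a subgroup $\tilde K$, which is a function of $K'$ and takes $O_{M,\eta}(1)$ values, with the following properties: $Q(\tilde K)=Q(K')$; $\tilde K\subset_{\eta/2}K'$; and every point of $K'\cap B(5)$ lies within $2^{-M-2}$ of $\tilde K\cap B(6)$.

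\emph{Step 1: resampling.} Let $n>M'$ and $i\le t\le i+n-M'$. Put
\[
V=(X_t,Y_j,W,\tilde K).
\]
Let $g$ be a point of $W$ nearest to $X_t$, and write $x^\flat=D_{2^t}(g^{-1}x)$. Then $X^\flat=kh$, where $k\in K\cap B(6)$ and $|h|\le2^{-M'}$.

Let $X^*$ have the same conditional distribution as $X$ given $(X_t,W')$, and be conditionally independent of all the other variables. Then $X^*$ has the same distribution as $X$, and $X^*_t=X_t$. Both $X^\flat$ and $(X^*)^\flat$ lie within $2^{-M'}$ of one coset of $K'$, and they lie within $4$ of each other. Thus $(X^*)^\flat=kh_1k'h_2$, where $k'\in K'\cap B(5)$ and $|h_1|,|h_2|\le2^{1-M'}$. By \eqref{eq:conj}, this point lies within $2^{-M}$ of $k(\tilde K\cap B(6))$.

For $z\in G$, define
\begin{align*}
U_0(z)&=\{u\in K\cap B(6):d(z,u(\tilde K\cap B(6)))\le3\cdot2^{-M}\},\\
U(z)&=\{u\in K\cap B(7):d(z,u(\tilde K\cap B(6)))\le4\cdot2^{-M}\},
\end{align*}
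and let $v(z)$ be the Lebesgue measure of $U(z)$ in $K$. Put $Z=(X^*_{t+M})^\flat$. Since $d(Z,(X^*)^\flat)\le2^{1-M}$, we have $k\in U_0(Z)$.

\emph{Step 2: three geometric estimates.} By \eqref{eq:conj}, $U(z)$ contains $U_0(z)(K\cap B(2^{-M'}))$. Hence $2^{-M'Q(K)}\lesssim v(Z)\lesssim1$. The integer $\lambda=\lceil-\log v(Z)\rceil$ therefore takes $O(M)$ values, and
\begin{equation}\label{eq:geom1}
\cov(U_0(Z),2^{-M'})\lesssim2^{M'Q(K)-\lambda}.
\end{equation}

Let $S=\{z\in G:v(z)\ge2^{-\lambda}\}$. This set is determined by $(V,\lambda)$, contains $Z$, and lies in $B(14)$. Since balls are ellipsoids, the sets $U_0(z)$ and $U(z)$ belong to a semialgebraic family that depends only on $G$. By (T3), $S$ belongs to a bounded tame family that depends only on $G$. Let $S_1$ be a $2^{-M}$-separated subset of $S$. By \eqref{eq:cov}, each $u\in K$ belongs to $U(z)$ for $O(2^{MQ(K')})$ points $z\in S_1$. Integrating in $u$ gives $2^{-\lambda}\#S_1\le\sum_{z\in S_1}v(z)\lesssim2^{MQ(K')}$, and so
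\begin{equation}\label{eq:geom2}
\cov(S,2^{-M})\lesssim2^{MQ(K')+\lambda}.
\end{equation}

If $u_1,u_2\in U(z)$, then $u_1^{-1}u_2\in(\tilde K\cap B(6))\,B(2^{3-M})\,(\tilde K\cap B(6))$. By \eqref{eq:norms}, this point lies within euclidean distance $O(2^{-M})$ of $\tilde K$. Suppose that $K\not\subset_\eta K'$. Then $K\not\subset_{\eta/2}\tilde K$, so $u_1^{-1}U(z)$ is a bounded subset of a slab in $K$ of width $O(2^{-M}/\eta)$. In this case $v(Z)\lesssim2^{-M}/\eta$. It follows that
\begin{equation}\label{eq:geom3}
\E\lambda\ge M\,\Prob(K\not\subset_\eta K')-O_\eta(1).
\end{equation}

\emph{Step 3: three entropy estimates.} By the construction of $X^*$,
\[
\Ent(X^*_{t+M}\mid V,X_{t+M'})\ge\Ent(X^*_{t+M}\mid V,X,W')=\Ent(X_{t+M}\mid X_t,W').
\]
Adding $\Inf(X^*_{t+M};X_{t+M'}\mid V)$ to both sides gives
\begin{equation}\label{eq:ent1}
\Ent(X^*_{t+M}\mid V)\ge\Ent(X_{t+M}\mid X_t,W')+\Ent(X_{t+M'}\mid V)-\Ent(X_{t+M'}\mid V,X^*_{t+M}).
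\end{equation}
Write $\mathcal E$ for any quantity that is $O(L)+O_m(\log2L)$. Apply Lemma \ref{lem:tame} with the variable $(V,X^*_{t+M})$, the set $U_0(Z)$, and $aL$ in place of $L$. By \eqref{eq:geom1},
\begin{equation}\label{eq:ent2}
\Ent(X_{t+M'}\mid V,X^*_{t+M})\le\theta\,\E\bigl(M'Q(K)-\lambda\bigr)+\sum_{l=0}^{aL-1}\phi_j(\theta;t+lm,m)+\mathcal E.
\end{equation}
Next, $\phi_0$ depends only on the distribution of $X$. So we may apply the lemma to $X^*$, with index $0$, parameter $\theta'$, the variable $(V,\lambda)$ and the set $S$. Since $\Ent(\lambda)=O(\log2M)$, estimate \eqref{eq:geom2} gives
\begin{equation}\label{eq:ent3}
\Ent(X^*_{t+M}\mid V)\le\theta'\,\E\bigl(MQ(K')+\lambda\bigr)+\sum_{l=0}^{L-1}\phi_0(\theta';t+lm,m)+\mathcal E.
\end{equation}
Combining \eqref{eq:ent1}, \eqref{eq:ent2} and \eqref{eq:ent3}, we obtain
\begin{equation}\label{eq:combined}
(\theta-\theta')\E\lambda\le\sum_{l=0}^{aL-1}\phi_j(\theta;t+lm,m)-F_t+\sum_{l=0}^{L-1}\phi_0(\theta';t+lm,m)-F'_t+\mathcal E,
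\end{equation}
where
\begin{align*}
F_t&=\Ent(X_{t+M'}\mid X_t,Y_j,W,\tilde K)-\theta M'\,\E Q(K),\\
F'_t&=\Ent(X_{t+M}\mid X_t,W')-\theta'M\,\E Q(K').
\end{align*}

\emph{Step 4: averaging.} The variables $W$, $W'$ and $\tilde K$ do not depend on $t$, and $\Ent(\tilde K)=O_{M,\eta}(1)$. Sum over $i\le t\le i+n-M'$. By \eqref{eq:telescope} and optimality,
\[
\sum_tF_t\ge M'\phi_j(\theta;i,n)-O_{M,\eta}(1)\qquad\text{and}\qquad\sum_tF'_t\ge M\phi_0(\theta';i,n)-O_M(1).
\]
Now sum \eqref{eq:combined} over $t$, use \eqref{eq:geom3}, divide by $nM$, apply $\avg{\cdot}$, and let $n\to\infty$. The result is that
\begin{align*}
(\theta-\theta')\limsup_{n\to\infty}\avg{\Prob(K\not\subset_\eta K')}
&\le a\bigl(\Phi_j(\theta,m)-\Phi_j(\theta)\bigr)+\bigl(\Phi_0(\theta',m)-\Phi_0(\theta')\bigr)\\
&\qquad+O\Bigl(\frac1m\Bigr)+O_{m,\eta}\Bigl(\frac{\log2L}{L}\Bigr).
\end{align*}
The left hand side does not depend on $L$ or $m$. Let $L\to\infty$, and then $m\to\infty$.
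\end{proof}

\subsection{Completion of the proof}
There exists $\eta>0$ such that
\begin{equation}\label{eq:stable}
\sum_{j=1}^Jc_jQ(K_j)-(c-1)Q(K)\le\kappa
\end{equation}
whenever $K\in\calS(G)$, $K_j\in\calS(H_j)$ and $K_j\subset_\eta K$ for all $j$. Otherwise, since $\calS(G)$ is compact and $Q$ is locally constant, there would be a counterexample with $K_j\subseteq K\cap H_j$ for all $j$, contrary to the definition of $\kappa$.

Fix a large integer $P$. For $0\le j\le J$ and $0\le l\le P$, choose an optimal coset for $\phi_j(l/P;i,n)$, with direction $K_{j,l}$. We may take all these cosets on one probability space, by making them conditionally independent given $(X,Y_1,\dots,Y_J)$. Using each as a competitor in \eqref{eq:phi} for the neighbouring values of $\theta$ in $[0,1]$, we find that
\[
\phi_j\Bigl(\frac{l\pm1}{P};i,n\Bigr)\ge\phi_j\Bigl(\frac lP;i,n\Bigr)\mp\frac nP\,\E Q(K_{j,l})-1.
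\]
Sum over $l$, with the upper signs when $j\ge1$ and the lower signs when $j=0$. By \eqref{eq:ends},
\begin{align*}
\frac1n\Ent(X_{i+n}\mid X_i,Y_j)&\le\frac1P\sum_{l=1}^P\E Q(K_{j,l})+O\Bigl(\frac1P+\frac Pn\Bigr),\\
\frac1n\Ent(X_{i+n}\mid X_i)&\ge\frac1P\sum_{l=1}^P\E Q(K_{0,l-1})-O\Bigl(\frac1P+\frac Pn\Bigr).
\end{align*}
In each line we have shifted the range of summation by one, at a cost of $O(1/P)$. Since $c>1$, it follows from \eqref{eq:stable} that
\begin{multline*}
\frac1n\Bigl(\sum_{j=1}^Jc_j\Ent(X_{i+n}\mid X_i,Y_j)-(c-1)\Ent(X_{i+n}\mid X_i)\Bigr)\\
\le\kappa+O\Bigl(\frac1P+\frac Pn+\sum_{j=1}^J\sum_{l=1}^P\Prob(K_{j,l}\not\subset_\eta K_{0,l-1})\Bigr).
\end{multline*}
Apply $\avg{\cdot}$. We have $\Ent(X_0)=O(1)$, so by \eqref{eq:telescope} and the assumed failure of \eqref{eq:entropy}, the average of the left hand side is at least $\kappa+\eps$. Let $n\to\infty$. Proposition \ref{prop:nested} gives $\eps\le O(1/P)$, which is false when $P$ is large.

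This proves Theorem \ref{thm:entropy}, and with it Theorem \ref{thm:main} and Corollary \ref{cor:fg}. \qed

\section{Remarks}\label{sec:rem}

\subsection{Computing the rank defect}
Two reductions help in computing $\kappa$. First, if $c\ge1$, then we may replace $K$ by the subgroup generated by the $K\cap H_j$. Second, we may replace $K$ by any limit of its images under automorphisms that commute with the dilations and preserve each $H_j$, since intersections can only grow in the limit.

As an illustration, let $\mathcal D$ be a finite subset of $\N^k$ that contains the unit vectors $1_i$ and is closed downwards in the coordinate order. Put $P(t)=(t^\alpha)_{0\ne\alpha\in\mathcal D}$, and define
\[
A_Rf(x)=\sum_{t\in\Z^k,\ \norm{t}\le R}f(x+P(t)).
\]
The $\ell^p$-improving problem for such sums is studied, for curves, in \cite{HKLMY,DHV}. For $I,I'\subseteq\{1,\dots,k\}$, let $w(I,I')$ be the sum of $|\alpha|$ over those $\alpha\in\mathcal D$ that are supported in $I\cup I'$ and satisfy $\alpha\ge1_i+1_{i'}$ for some $i\in I$ and $i'\in I'$. If $1<p\le q<\infty$, then $\norm{A_R}_{\ell^p\to\ell^q}=R^{\kappa+o(1)}$, where
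\[
\kappa=\max_{I,I'}\Bigl(\frac{\#I}{q}+\frac{\#I'}{p'}-\Bigl(\frac1p-\frac1q\Bigr)w(I,I')\Bigr).
\]

To see this, give the maximal ideal $\mathfrak m$ of the ring $\R[u_1,\dots,u_k]/(u^\alpha:\alpha\notin\mathcal D)$ the basis $u^\alpha/\alpha!$, so that $P(t)=e^{t\cdot u}-1$. The maps $z\mapsto e^{t\cdot u}z+x$ of the ring, where $t\in\R^k$ and $x\in\mathfrak m$, form a Carnot group, in which the integer points are a lattice. Let $H_1$ and $H_2$ be the stabilisers of $1$ and $0$, and let $\bsp=(p,q')$. The quotient maps send $(t,x)$ to $x+P(t)$ and to $x$.

Apply the automorphisms induced by $u_i\mapsto r^iu_i$, and let $r\to0$. The two reductions show that it suffices to consider the subgroups generated by coordinate subspaces of $H_1$ and $H_2$. These are rational, and have homogeneous dimensions $\#I+\#I'+w(I,I')$. Corollary \ref{cor:fg} now gives the claim for $x$ in a box with sides $R^{|\alpha|}$. We may sum over such boxes because $1/p+1/q'\ge1$.

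\subsection{What remains open}
Our argument gives no effective bound for $C_\eps$, and we have not removed the factors $\delta^{-\eps}$ and $R^\eps$. In particular, we have not shown that the rank condition makes $\BL_R(G,\bsH,\bsp)$ bounded as $R\to\infty$.

The two exponents in Corollary \ref{cor:fg} may differ. For instance, take $n=2$ and $A=\operatorname{diag}(1,-2)$ in Example \ref{ex:maslov}. The form $x\cdot Ax$ has nontrivial real zeros but no rational ones. Hence $\kappa_\Gamma=0<\kappa$ for the integer Heisenberg group when $3/2<p\le2$. By Theorem \ref{thm:main}, $\kappa$ is the correct exponent for separated subsets of $G$. We have not determined the exponent for subsets of a fixed lattice in such cases.

\end{document}
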